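\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\art}{\mathrm{art}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Hermitian lattices and congruence subgroups]{Lattices in simple Hermitian groups of higher rank have the congruence subgroup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the simple algebraic groups over totally real fields whose noncompact real localizations are Hermitian of rank at least two. The argument is the same for all types, and it covers the anisotropic trialitarian forms of type $\mathsf D_4$. As a consequence, the $S$-arithmetic subgroups of these groups have polynomial index growth. The proof uses rational curves on reductions of Shimura varieties to establish a reciprocity law for arbitrary finite coverings. Its last step uses the recently announced proof of the Margulis--Platonov conjecture.
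\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an absolutely almost simple simply connected algebraic group over a number field $K$, and let $S$ be a finite set of valuations of $K$ containing the archimedean ones. The $S$-arithmetic subgroups and the $S$-congruence subgroups define two completions of $G(K)$. The kernel $C^S(G)$ of the map from the first to the second is the {\bf congruence kernel}, and $G$ has the {\bf congruence subgroup property} when this kernel is finite. Serre \cite{Se} conjectured that this is so whenever $\sum_{v\in S}\mathrm{rk}_{K_v}G\ge2$ and $G$ is isotropic at every nonarchimedean $v\in S$.

For $K$-isotropic groups the conjecture is a theorem of Raghunathan \cite{Rag}, which followed the work of Bass--Milnor--Serre, Matsumoto and others. For anisotropic groups, Kneser, Rapinchuk and Tomanov treated the types $\mathsf B$, $\mathsf C$, $\mathsf E_7$, $\mathsf E_8$, $\mathsf F_4$, $\mathsf G_2$, the classical forms of type $\mathsf D$, and certain unitary groups; see the survey \cite{PR2}. Their method depends on a supply of large $K$-subgroups. It leaves out the trialitarian forms of type $\mathsf D_4$, type $\mathsf E_6$, and most groups of type $\mathsf A$. For arbitrary anisotropic groups the conclusion is known for certain infinite sets $S$ of positive density \cite{PR3}, \cite{Rap}.

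Bounded generation implies the congruence subgroup property under natural assumptions \cite{Lub}, \cite{PlR}, and for a long time it was a candidate for a uniform proof. Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} closed this route by showing that infinite $S$-arithmetic subgroups of anisotropic groups are never boundedly generated. They proposed to prove polynomial index growth instead \cite[Problem II]{CRRZ}. This raises the following.

\vskip2mm
\noindent{\bf Question.} {\it Is there an approach to Serre's conjecture for anisotropic groups that needs neither bounded generation nor special subgroups?}
\vskip2mm

We give such an approach for the groups that satisfy the following condition.

\vskip2mm
\noindent(Herm) {\it The field $K$ is totally real, the group $G(K_v)$ is noncompact for some real place $v$, and for every such $v$ it is of Hermitian type and has rank at least $2$.}
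\vskip2mm

\noindent The groups allowed at the noncompact places are, up to local isomorphism, $\mathrm{SU}(a,b)$ with $a,b\ge2$, $\mathrm{Sp}_{2n}(\mathbb R)$ with $n\geq2$, $\mathrm{SO}(n,2)$ with $n\ge3$, $\mathrm{SO}^*(2n)$ with $n\ge4$, $\mathsf E_{6(-14)}$ and $\mathsf E_{7(-25)}$. Outside type $\mathsf A$ the rank condition is automatic.

\begin{thm}\label{T:main}
Let $G$ satisfy {\rm(Herm)}, and assume that $G$ is isotropic at every nonarchimedean $v\in S$. Then $C^S(G)$ is central and finite. If $G$ is not of type $\mathsf A$, then $C^S(G)$ is trivial.
\end{thm}

In particular, every subgroup of finite index in a trialitarian arithmetic lattice of $\mathrm{Spin}(6,2)$ is a congruence subgroup. The theorem also covers $\mathsf E_{6(-14)}$ and unitary groups over division algebras of any degree. In terms of Lie groups we obtain a statement with no exceptions.

\begin{cor}\label{C:lattices}
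Every lattice in a simple Lie group of Hermitian type with finite center and real rank at least $2$ has the congruence subgroup property. So does every irreducible lattice in a product of such groups.
\end{cor}

For a group $\Lambda$, let $\Lambda^{(n)}$ be the subgroup generated by the $n$-th powers. The next corollary solves Problem II of \cite{CRRZ}, in its strong form, for our groups.

\begin{cor}\label{C:PIG}
Let $\Lambda$ be an $S$-arithmetic subgroup of a group satisfying {\rm(Herm)}. There is an integer $k$ such that $[\Lambda:\Lambda^{(n)}]\le n^k$ for all $n\ge1$.
\end{cor}

Behind these results is a statement about Shimura varieties. Let $X$ be a connected Shimura variety attached to $G$. Each special point $x\in X$ has a reflex field $E(x)$, and Shimura's reciprocity law says that $x$ is defined over an abelian extension of $E(x)$. We show that this persists in every finite covering, congruence or not.

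\begin{thm}\label{T:rec}
Let $G$ be anisotropic and satisfy {\rm(Herm)}, and let $Y\to X$ be a connected finite \'etale covering. Then $Y\to X$ is defined over a number field $E$ with the following property: every point of $Y$ above a special point $x$ is rational over the maximal abelian extension of $E\cdot E(x)$.
\end{thm}

Let us describe the method. We reduce modulo primes $p$ whose Frobenius element looks like complex conjugation. The one-dimensional Ekedahl--Oort strata then form a configuration of curves that stays connected in every covering. The rank hypothesis makes these curves rational, and as a result all points of $Y$ above the nodes of the configuration are defined over $\F_{p^2}$. By Chebotarev's theorem, all elements in a certain coset of a Galois group then act as involutions. This forces the group to act through an abelian quotient, which is Theorem \ref{T:rec}. Finally, lifting Frobenius elements to special points shows that a covering with this property is invariant under Hecke operators.

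Several ingredients have a history. Ihara \cite{Ih} discovered the link between the congruence subgroup problem and the splitting of supersingular points, for modular curves. For the Siegel moduli space the rational curves are those of Moret-Bailly \cite{MB}, and the connectedness of their union is due to Oort \cite{Oo}. The flag spaces of \S\ref{S:key} come from \cite{EvdG} and \cite{GK}. Deducing centrality from large centralizers goes back to Serre \cite{Se} and was developed in \cite{PR3}.

We rely on three works that are at present preprints. The integral models of exceptional Shimura varieties are taken from \cite{BST} and \cite{MY}; the facts used are listed in Theorems \ref{T:lift} and \ref{T:models}. The Margulis--Platonov conjecture \cite{OAI} is used only in Proposition \ref{P:red}(ii). Without it, we prove that the centralizer of the congruence kernel projects onto $G(K_w)$ for every finite place $w$ at which $G$ is isotropic.

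The paper is organized as follows. In \S\ref{S:red} we reduce Theorem \ref{T:main} to a statement about coverings. In \S\ref{S:special} we show that the reciprocity law implies Hecke invariance. The key statement in characteristic $p$ is proved in \S\ref{S:key}, and the main results in \S\ref{S:main}. In \S\ref{S:final} we discuss the limits of the method.

\section{A reduction to coverings of Shimura varieties}\label{S:red}

In view of \cite{Rag}, we assume from now on that $G$ is $K$-anisotropic. In this section and the next we use only that $G$ is compact or Hermitian at each archimedean place, and noncompact at one of them at least.

Let $C$ be the congruence kernel for the set of archimedean places. By strong approximation there is an exact sequence
$$1\to C\to\widehat G\stackrel{\pi}{\to}G(\A_{K,f})\to1 .$$
Call a finite place $w$ {\bf isotropic} if $G$ is $K_w$-isotropic. For such $w$, the group $G(K_w)$ has no proper subgroup of finite index. By a theorem of Tits \cite{Pr}, every proper open subgroup of $G(K_w)$ is compact.

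\begin{prop}\label{P:red}
Suppose that for every isotropic $w$, the open subgroups of $C$ normalized by $\pi^{-1}(G(K_w))$ form a base of neighborhoods of $1$. Then:

{\rm(i)} $\pi(Z_{\widehat G}(C))\supset G(K_w)$ for every isotropic $w$;

{\rm(ii)} the conclusions of Theorem \ref{T:main} hold for $G$.
\end{prop}

\begin{proof}
(i) Let $D\subset C$ be open and normalized by $H=\pi^{-1}(G(K_w))$. The kernel $H_D$ of the action of $H$ on $C/D$ is closed and of finite index, so $\pi(H_D)=G(K_w)$. The fibers of $\pi$ are compact. Hence $\bigcap_DH_D$ also maps onto $G(K_w)$, and this intersection centralizes $C$.

(ii) The Margulis--Platonov conjecture asserts that every noncentral normal subgroup of $G(K)$ is the preimage of an open normal subgroup of $\prod G(K_v)$, the product being over the anisotropic finite places. It is proved in \cite{OAI}. Under this conjecture, (i) implies that $C$ is central \cite[Proposition 2.5]{PR3}; see also \cite[\S2]{Rap}. A central congruence kernel is then dual to the metaplectic kernel. By \cite{PR1}, the metaplectic kernel is finite, and outside type $\mathsf A$ it is trivial as soon as $G(K_v)$ is not simply connected for some real $v$. This holds at a Hermitian place.

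For general $S$, let $\widehat G^S$ be the $S$-arithmetic completion and let $C'$ be the image of $C$ in $C^S(G)$. Then $C'$ is central, and we get a continuous homomorphism $G(\A_{K,f})\to\widehat G^S/C'$ with dense image. For finite $v\in S$ it sends $G(K_v)$ into the profinite group $C^S(G)/C'$, hence to $1$. So it induces a continuous section over the $S$-congruence completion. The image of this section is closed and dense, and therefore $C^S(G)=C'$.
\end{proof}

Let $\bG=\mathrm R_{K/\Q}(G^{\rm ad})$. We denote elements of $G$ and their images in $\bG$ by the same letters. There is a Shimura datum $(\bG,\cD)$; fix a connected component $\cD^+$ of $\cD$. For a neat compact open subgroup $U=\prod U_\ell$ of $\bG(\A_f)$, the variety
$$\Sh_U=\bG(\Q)\backslash\cD\times\bG(\A_f)/U$$
is smooth and projective, and has a canonical model over the reflex field (see \cite{Mil}). Fix $U$, and put
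$$\Gamma=\bG(\Q)^+\cap U,\qquad X=\Gamma\backslash\cD^+\subset\Sh_U .$$
A small enough congruence subgroup of $G(K)$ embeds in $\Gamma$ with finite index, so $C\subset\widehat\Gamma$. Each normal subgroup $N\subset\Gamma$ of finite index gives a Galois covering $Y=N\backslash\cD^+\to X$, which is defined over a number field. The groups $C\cap\widehat N$ form a base of neighborhoods of $1$ in $C$.

We take $\Qb\subset\mathbb C$ and write $\iota$ for complex conjugation. A point $x=[h,a]$ is {\bf special} if $h$ factors through a $\Q$-torus. Let $T_x$ be the smallest such torus, $\mu_x\in X_*(T_x)$ the Hodge cocharacter, and $E(x)$ the field of definition of $\mu_x$. The Galois conjugates of $\mu_x$ span $X_*(T_x)\otimes\Q$. Since $T_x(\mathbb R)$ is compact, we have $\iota\mu_x=-\mu_x$.

For a number field $L\supset E(x)$, let $r_L\colon\mathrm R_{L/\Q}\mathbb G_m\to T_x$ be the norm of $\mu_x$. With a suitable normalization of the Artin map, the reciprocity law reads
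\begin{equation}\label{E:rec}
\art(s)\,[h,a]=[h,\,r_L(s)a]\qquad(s\in\A_{L,f}^\times).
\end{equation}

\begin{defn}\label{D:ab}
A covering $Y\to X$ is {\bf abelian at special points} if it is defined over a finite Galois extension $E/\Q$ such that every point of $Y$ above a special point $x$ is rational over $(E\cdot E(x))^{\rm ab}$.
\end{defn}

\section{On special points and Hecke invariance}\label{S:special}

The purpose of this section is to prove the following.

\begin{thm}\label{T:hecke}
Let $N\subset\Gamma$ be a normal subgroup of finite index such that $Y=N\backslash\cD^+$ is abelian at special points. Then $D=C\cap\widehat N$ is normalized by $\pi^{-1}(G(K_w))$ for every isotropic $w$.
\end{thm}

We need a supply of special points. It comes from the generalization of the Serre--Tate canonical lift in \cite[\S\S1 and 8]{BST}; see also \cite[Theorem K]{MY}.

\begin{thm}\label{T:lift}
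Spread out a Shimura variety over a ring of $n$-integers of its reflex field. For almost all primes, the special fiber has a dense open subset, the $\mu$-ordinary locus, in which every point over a finite field $\kappa$ lifts to a special point over $W(\kappa)$.
\end{thm}

Call a cocharacter of a maximal torus of $\bG$ {\bf small} if its pairing with every root is $0$ or $\pm1$. A maximal torus has finitely many small cocharacters. All Galois conjugates of $\mu_x$ are small.

\begin{lemma}\label{L:powers}
There is an integer $m_0\geq1$, depending only on $\bG$, with the following property. Suppose that $T_x$ is a maximal torus and $E/\Q$ is finite Galois, and put $L=E\cdot E(x)$. Then for every prime $\ell$, the group $r_L((L\otimes\Q_\ell)^\times)$ contains all $m_0[E:\Q]$-th powers in $T_x(\Q_\ell)$.
\end{lemma}

\begin{proof}
On cocharacters, $r_{E(x)}$ is the natural map from the permutation module on the Galois orbit of $\mu_x$ to $X_*(T_x)$. Its image has finite index and is generated by small cocharacters. So its cokernel is killed by an integer $m_1$ that depends only on $\bG$. The Galois group acts on both modules through a subgroup of the automorphism group of the root system, whose order we call $m_2$. By averaging we get a $\Q$-homomorphism $j\colon T_x\to\mathrm R_{E(x)/\Q}\mathbb G_m$ such that $r_{E(x)}\circ j$ is the $m_1m_2$-th power map. On $\mathrm R_{E(x)/\Q}\mathbb G_m$ we have $r_L=r_{E(x)}^{[L:E(x)]}$, and $[L:E(x)]$ divides $[E:\Q]$. So we can take $m_0=m_1m_2$.
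\end{proof}

\noindent{\it Proof of Theorem \ref{T:hecke}.}
Let $E$ be as in Definition \ref{D:ab}, and let $\ell$ be the prime below $w$. Choose an element $g_0$ of a $K_w$-split torus of $G$ that generates an unbounded subgroup of $G(K_w)$. Let $T_1$ be a maximal $\Q_\ell$-torus of $\bG$ containing $g_0$, and put $g_\ell=g_0^{m_0[E:\Q]}$.

The normalizer of $D$ in $\widehat G$ is open and contains $C$. Let $\mathcal U$ be its image in $G(\A_{K,f})$. By Tits's theorem it suffices to show that $g_\ell\in\mathcal U$. By strong approximation there is $g\in G(K)$ such that $g_\ell^{-1}g$ lies in $\mathcal U$ and maps into $U$. So it suffices to prove that
\begin{equation}\label{E:goal}
\xi\in\widehat N\iff\xi\in g\widehat Ng^{-1}\qquad\text{for every }\xi\in C.
\end{equation}
We fix $\xi$ and proceed in four steps.

\vskip1mm
\noindent{\bf Step 1.} {\it A generic element.} Put
$$U'=U\cap g_\ell Ug_\ell^{-1},\quad\Gamma'=\Gamma\cap g\Gamma g^{-1},\quad N'=N\cap gNg^{-1},\quad X'=\Gamma'\backslash\cD^+\subset\Sh_{U'} .$$
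The inclusion $\Gamma'\subset U'_\ell$ extends to a homomorphism $\widehat{\Gamma'}\to U'_\ell$. It kills $C$, and by strong approximation it maps $\widehat{N'}$ onto an open subgroup.

Choose a finite set $\Xi$ of nontrivial characters of $T_1$, defined over $\Qb_\ell$, as follows. It contains the roots, and for each proper subtorus generated by small cocharacters it contains a character trivial on that subtorus. Call $t\in T_1(\Q_\ell)$ {\it generic} if no $\chi(t)$ with $\chi\in\Xi$ is a root of unity. These values lie in a fixed local field, which has finitely many roots of unity. So the generic elements form an open set that meets every open subgroup of $T_1(\Q_\ell)$.

Take $\hat t\in\widehat{N'}$ whose image $t$ is a generic element of $T_1(\Q_\ell)$, and put $\gamma=\hat t\xi$. Since $t$ is regular, the conjugation map $\bG\times T_1\to\bG$ is a submersion at $(1,t)$. Hence there is an open normal subgroup $U''\subset U'$, differing from $U'$ only at $\ell$, such that every element of $tU''_\ell$ has the form
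\begin{equation}\label{E:near}
kt'k^{-1},\qquad\text{with $t'\in T_1(\Q_\ell)$ generic and }kg_\ell k^{-1}\in g_\ell U_\ell .
\end{equation}

\vskip1mm
\noindent{\bf Step 2.} {\it Realizing $\gamma$ as a Frobenius element.} Let $V=(N'\cap U'')\backslash\cD^+$, a Galois covering of $X'$. The maps $h\mapsto h$ and $h\mapsto g^{-1}h$ induce morphisms $q_1,q_2\colon V\to Y$. They cover the morphisms $X'\to X$ given by $[h,1]\mapsto[h,1]$ and $[h,1]\mapsto[h,g_\ell]$. Choose a number field $E'\supset E$ over which all these morphisms, the morphism $V\to\Sh_{U''}$, and all deck transformations of $V\to X'$ and of $Y\to X$ are defined.

At almost all primes of $E'$, the covering $V\to X'$ reduces to a geometrically connected \'etale covering with the same Galois group. Fix such a prime for which Theorem \ref{T:lift} holds at level $U'$. By Chebotarev's theorem for varieties over finite fields, the deck transformation $\gamma^{-1}$ is a Frobenius element of some closed $\mu$-ordinary point. Lift this point to a special point $z$ over the Witt vectors of its residue field.

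We obtain an element $f\in\Gal(\Qb/E')$ that fixes $z$, and a point $b\in V(\Qb)$ above $z$ with $fb=\gamma^{-1}b$. Let $h\in\cD^+$ represent $b$, so that $z=[h,1]$. Put $x_1=[h,1]$ and $x_2=[h,g_\ell]$, viewed in $X$. The element $f$ fixes $x_1$ and $x_2$ and commutes with the deck transformations of $Y$. Looking at $q_1(b)$ and $q_2(b)$, we find that
\begin{equation}\label{E:fibers}
f\text{ fixes the fiber }Y_{x_1}\text{ pointwise}\iff\xi\in\widehat N,\qquad
f\text{ fixes }Y_{x_2}\text{ pointwise}\iff\xi\in g\widehat Ng^{-1}.
\end{equation}

\vskip1mm
\noindent{\bf Step 3.} {\it The torus $T=T_z$ is maximal, and $f$ fixes $E(z)$.} The tower of all levels at $\ell$ is a $U'_\ell$-torsor over $\Sh_{U'}$. On the stabilizer of $z$ in $\Gal(\Qb/E')$ it defines a homomorphism $\rho$ to $U'_\ell$, by the rule $\tau[h,1]=[h,\rho(\tau)]$. By construction $u=\rho(f)$ lies in $tU''_\ell$, so $u=kt'k^{-1}$ as in \eqref{E:near}.

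By \eqref{E:rec} there is a finite Galois extension $F/\Q$, containing $E'$ and $E(z)$, such that $z$ is rational over $F$ and $\rho(\Gal(\Qb/F))\subset T(\Q_\ell)$. Moreover $\rho(\art(s))=r_F(s)$ for all $s\in(F\otimes\Q_\ell)^\times$ close to $1$.

Thus $u^n\in T(\Q_\ell)$ for some $n\ge1$. This element is regular, so $k^{-1}Tk\subset T_1$. The subtorus $k^{-1}Tk$ is generated by small cocharacters and contains $t'^n$. Since $t'$ is generic, $k^{-1}Tk=T_1$.

In particular $u\in T(\Q_\ell)$, so $\rho(f\tau f^{-1})=\rho(\tau)$ for all $\tau\in\Gal(\Qb/F)$. Taking $\tau=\art(s)$, we get $r_F(f(s))=r_F(s)$ for all $s$ close to $1$. Hence $r_F\circ f=r_F$ as morphisms of tori. On cocharacters this says that $f\mu_z=\mu_z$.

\vskip1mm
\noindent{\bf Step 4.} {\it Conclusion.} Let $L=E\cdot E(z)$. By Step 3, $f\in\Gal(\Qb/L)$ and $kg_0k^{-1}\in T(\Q_\ell)$. Lemma \ref{L:powers} gives $s\in(L\otimes\Q_\ell)^\times$ with $r_L(s)=kg_\ell k^{-1}\in g_\ell U_\ell$. Let $\tau\in\Gal(\Qb/L)$ lift $\art(s)$. By \eqref{E:rec} we have $\tau x_1=x_2$, so $\tau$ maps $Y_{x_1}$ bijectively onto $Y_{x_2}$.

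By hypothesis, all points of these two fibers are rational over $L^{\rm ab}$. So this bijection commutes with $f$. Together with \eqref{E:fibers}, this proves \eqref{E:goal}. \hfill$\Box$

\section{The key statement in characteristic $p$}\label{S:key}

We now assume (Herm). Let $Y\to X$ be a connected finite \'etale covering. Fix a special point $x_0=[h_0,1]\in X$, a point $y_0\in Y$ above it, and a maximal $\Q$-torus $T_0$ through which $h_0$ factors. The group $T_0(\mathbb R)$ is compact. Choose a finite Galois extension $E/\Q$ that splits $T_0$ and over which $Y\to X$ and $y_0$ are defined.

Call a prime of $E$ {\bf inert} if it is unramified and its Frobenius element in $\Gal(E/\Q)$ is $\iota$. Its residue field is then $\F=\F_{p^2}$. We fix an inert prime with $p$ sufficiently large. In this section, $X$, $Y$ and $\bG$ denote the reductions of fixed integral models. Thus $X$ and $Y$ are smooth, projective and geometrically connected over $\F$. The morphism $Y\to X$ is finite \'etale, the canonical bundle $\omega_X$ is ample, and $\bG$ is an adjoint semisimple group over $\F_p$.

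\vskip1mm
\noindent{\bf 4A. Zips, crystals and split points.} The Frobenius $\sigma$ acts on $X_*(T_0)$ as $-1$. In particular $\sigma\mu=-\mu$ for $\mu=\mu_{x_0}$. So the centralizer $\mathbf M$ of $\mu$ is defined over $\F_p$. The parabolic subgroup $P$ of the Hodge filtration, which has Levi factor $\mathbf M$, is equal to the Frobenius twist of its opposite.

Accordingly, a {\it $\bG$-zip} of type $\mu$ consists here of a $\bG$-torsor $I$, two reductions $I_P$ and $I'_P$ of $I$ to $P$, and an isomorphism from the Frobenius pullback of the $\mathbf M$-torsor of $I_P$ to the $\mathbf M$-torsor of $I'_P$. The stack of zips is $[\mathbf E\backslash\bG]$, where
$$\mathbf E=\{(a,b)\in P\times P:\ \mathrm{Fr}(\bar a)=\bar b\text{ in }\mathbf M\}$$
acts by $g\mapsto agb^{-1}$. By \cite{PWZ}, the orbits of $\mathbf E$ are indexed by the minimal coset representatives $\omega$ for the Weyl group of $\mathbf M$ in that of $\bG$. The orbit of $\omega$ has dimension $\dim P+\ell(\omega)$. By Lang's theorem the smallest orbit is $P$ itself. It classifies the zips with $I_P=I'_P$.

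The following facts hold for every Shimura variety at almost all primes. For exceptional Shimura varieties they are due to Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}, building on the appendix by Esnault and Groechenig to \cite{PST}. The smoothness in (a) was first proved, for Hodge type, in \cite{Zh}.

\begin{thm}\label{T:models}
{\rm(a)} There is a $\bG$-zip on $X$ whose classifying map $\zeta\colon X\to[\mathbf E\backslash\bG]$ is smooth. The tangent bundle of $X$ is $I_P\times^P(\mathrm{Lie}\,\bG/\mathrm{Lie}\,P)$.

{\rm(b)} There is a locally free crystal $M$ on $X$, with a Frobenius automorphism $\varphi$ of $M[1/p]$, whose reduction is the zip attached to the adjoint representation. Explicitly, at a point $x$ with perfect residue field, the filtrations of $M_x/pM_x$ defined by $I_P$ and $I'_P$ are
$$\Fil^i=\mathrm{im}(M_x\cap p^i\varphi^{-1}M_x),\qquad\Fil_i=\mathrm{im}(M_x\cap p^{-i}\varphi M_x),$$
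and the isomorphisms between their graded pieces are induced by $p^{-i}\varphi$.

{\rm(c)} If a point $\tilde x$ over $W(\F)$ lifts $x$, then the $p$-adic Galois representation at $\tilde x$ attached to the adjoint representation is crystalline, with isocrystal $M_x[1/p]$.
\end{thm}

\begin{defn}
A point $x\in X(\F)$ is {\bf split} if the linear automorphism $\varphi^2$ of $M_x[1/p]$ is the identity.
\end{defn}

Here is the key statement.

\begin{thm}\label{T:key}
Suppose that some point of $Y(\F)$ lies above a split point. Then every geometric point of $Y$ above a split point is rational over $\F$.
\end{thm}

\noindent{\bf 4B. Connectedness.} The preimages under $\zeta$ of the $\mathbf E$-orbits are the Ekedahl--Oort strata. Since $\zeta$ is smooth, the stratum indexed by $\omega$ is smooth of pure dimension $\ell(\omega)$. Let $\Sigma_j$ be the union of the strata of dimension at most $j$. It is closed, and $\Sigma_0$ is the locus where $I_P=I'_P$.

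\begin{lemma}\label{L:conn}
The preimage of $\Sigma_1$ in $Y$ is geometrically connected.
\end{lemma}

\begin{proof}
The character of $\mathbf M$ that defines $\omega_X$ is admissible in the sense of Goldring and Koskivirta, because $p$ is large. By \cite[Theorem I.1.1]{GK}, each stratum is then the nonvanishing locus, inside its closure, of a section of a power of $\omega_X$. Since $\omega_X$ is ample, the strata are affine.

Let $Y_j$ be the preimage of $\Sigma_j$ in $Y_{\overline\F}$. Then $Y_j\setminus Y_{j-1}$ is smooth and affine of pure dimension $j$. By Artin vanishing and Poincar\'e duality, its \'etale cohomology with compact support vanishes in degrees less than $j$. For $j\ge2$ this gives $H^0(Y_j)\simeq H^0(Y_{j-1})$. As $Y_{\dim X}=Y_{\overline\F}$ is connected, so is $Y_1$.
\end{proof}

\noindent{\bf 4C. Rational curves.} Choose a maximal torus $T$ and a Borel subgroup $B_{\mathbf M}\supset T$ of $\mathbf M$, both defined over $\F_p$. Let $B=B_{\mathbf M}R_u(P)$, and call the roots of $B$ positive. The tori $T$ and $T_0$ are conjugate in $\mathbf M$, and $\sigma$ preserves the positive roots of $\mathbf M$. It follows that $\sigma$ acts on the characters of $T$ as $-w_{\mathbf M}$, where $w_{\mathbf M}$ is the longest element of the Weyl group of $\mathbf M$. In particular, $T$ splits over $\F$.

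The simple roots outside $\mathbf M$ correspond to the noncompact real places of $K$, one in each of the corresponding simple factors. Let $\alpha$ be one of them, and let $\theta$ be the highest root of its factor. The nilradical of $\mathrm{Lie}\,P$ in this factor is an irreducible $\mathbf M$-module with extreme weights $\alpha$ and $\theta$. So $w_{\mathbf M}\alpha=\theta$, and
\begin{equation}\label{E:swap}
\sigma\alpha=-\theta,\qquad\sigma\theta=-\alpha .
\end{equation}
In an extended Dynkin diagram, a special node is adjacent to the affine node only when it is an end node of type $\mathsf A_n$. This is the case of the real form $\mathrm{SU}(n,1)$, which (Herm) excludes. Hence
\begin{equation}\label{E:orth}
\langle\theta,\alpha^\vee\rangle=0 .
\end{equation}
This is the only place where the rank hypothesis enters our argument.

Let $\mathrm{Fl}=I_P/B\to X$ be the flag bundle. On $\mathrm{Fl}$ there is a tautological reduction $I_B$ of $I_P$ to $B$. Through the zip isomorphism it induces a reduction $I'_B$ of $I'_P$ to $B$. For a character $\lambda$ of $T$, let $\cL(\lambda)$ and $\cL'(\lambda)$ be the line bundles attached to $I_B$ and $I'_B$. By construction,
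\begin{equation}\label{E:frob}
\cL'(\lambda)\simeq\cL(p\,\sigma\lambda).
\end{equation}
Put $\mathbf E'=\mathbf E\cap(B\times B)$. Then $\mathrm{Fl}$ is the base change along $\zeta$ of the map $[\mathbf E'\backslash\bG]\to[\mathbf E\backslash\bG]$. So the relative position of $I_B$ and $I'_B$ is a smooth map $\mathrm{Fl}\to[B\backslash\bG/B]$.

Let $P_\alpha\supset B$ be the minimal parabolic subgroup attached to $\alpha$, and let $Z_\alpha\subset\mathrm{Fl}$ be the preimage of $P_\alpha$. Since $\dim\mathrm{Fl}=\dim\bG/B$, the scheme $Z_\alpha$ is a smooth projective curve over $\F$, possibly disconnected. The preimage of $B$ is a reduced divisor on $Z_\alpha$, and we call its points {\bf marked}. As $P\cap P_\alpha=B$, the marked points are exactly the points of $Z_\alpha$ above $\Sigma_0$.

\begin{prop}\label{P:curves}
{\rm(i)} The images of the curves $Z_\alpha$ in $X$ cover $\Sigma_1$.

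{\rm(ii)} Let $Z$ be a geometric component of $Z_\alpha$ that has a marked point. Then $Z$ has genus $0$ and exactly $p^2+1$ marked points.
\end{prop}

\begin{proof}
(i) The set $\mathbf E\cdot P_\alpha$ is irreducible. It is closed because $\mathbf E/\mathbf E'=P/B$ is proper. It properly contains $P$, and its dimension is at most $\dim P_\alpha+\dim P/B=\dim P+1$. So it is the closure of an orbit of dimension $\dim P+1$. Different roots $\alpha$ lie in different simple factors, so they give different orbits. The number of orbits of this dimension equals the number of simple roots outside $\mathbf M$, so all of them occur. Finally, the image of $Z_\alpha$ is the preimage of $\mathbf E\cdot P_\alpha$ under $\zeta$.

(ii) Let $\Delta$ be the sum of the positive roots. By Theorem \ref{T:models}(a), the determinant of the tangent bundle of $\mathrm{Fl}$ is $\cL(-\Delta)$. The normal bundle of $Z_\alpha$ is attached to the $B$-module $\mathrm{Lie}\,\bG/\mathrm{Lie}\,P_\alpha$, so its determinant is $\cL(-\Delta+\alpha)$. Therefore the tangent bundle of $Z$ is $\cL(-\alpha)$. Call its degree $d$, and let $m>0$ be the number of marked points of $Z$.

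Over $Z$, the torsors $I_B$ and $I'_B$ generate the same $P_\alpha$-torsor. They define two sections $s$ and $s'$ of the associated $\mathbb P^1$-bundle, with normal bundles $\cL(-\alpha)$ and $\cL'(-\alpha)$. These sections meet transversally at the marked points. The difference $s-s'$ is numerically a multiple of a fiber, so $(s-s')^2=0$. This gives
$$d+\deg\cL'(-\alpha)=2m .$$
By \eqref{E:orth}, $\theta$ extends to a character of $P_\alpha$, so $\cL(\theta)\simeq\cL'(\theta)$ on $Z$. Using \eqref{E:swap} and \eqref{E:frob} twice, we obtain
$$\deg\cL'(-\alpha)=p\deg\cL(\theta)=p\deg\cL'(\theta)=p^2\deg\cL(-\alpha)=p^2d .$$
Thus $(p^2+1)d=2m>0$. A curve whose tangent bundle has positive degree has genus $0$, and then $d=2$. So $m=p^2+1$.
\end{proof}

\noindent{\bf 4D. Proof of Theorem \ref{T:key}.} We first relate split points to marked points.

\begin{lemma}\label{L:split}
A split point $x$ lies in $\Sigma_0$, and every marked point above $x$ is rational over $\F$.
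\end{lemma}

\begin{proof}
Since $\varphi^2=1$, we have $\varphi^{-1}M_x=\varphi M_x$. Theorem \ref{T:models}(b) then gives $\Fil^i=\Fil_{-i}$ for all $i$. So $I_P=I'_P$ at $x$, that is, $x\in\Sigma_0$.

It also follows that $\varphi$ induces a $\sigma$-linear automorphism $\bar\varphi$ of the Levi algebra $\mathfrak m_x=\Fil^0/\Fil^1$, with $\bar\varphi^2=1$. A marked point above $x$ is a Borel subalgebra of $\mathfrak m_x\otimes_\F\overline\F$ stable under $\bar\varphi\otimes\sigma$. Such a subalgebra is stable under $(\bar\varphi\otimes\sigma)^2=1\otimes\sigma^2$, so it is defined over $\F$.
\end{proof}

\begin{lemma}\label{L:const}
If a morphism $\mathbb P^1_\F\to X$ sends one rational point to a split point, then it sends all rational points to split points.
\end{lemma}

\begin{proof}
The pullback of $M$ is a vector bundle with connection on the formal projective line over $W(\F)$. It is algebraic by Grothendieck's existence theorem. A vector bundle with connection on $\mathbb P^1$ in characteristic zero is trivial. So the pulled back isocrystal is constant, and its fibers at all rational points are isomorphic, compatibly with $\varphi$.
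\end{proof}

Call a geometric point of $Y$ {\it good} if it is rational over $\F$ and lies above a split point. Let $Y_1$ be the preimage of $\Sigma_1$ in $Y_{\overline\F}$. Suppose that an irreducible component $R$ of $Y_1$ contains a good point $y$. We claim that every point of $R$ above $\Sigma_0$ is good.

By Proposition \ref{P:curves}(i), $R$ is the image of a geometric component $\tilde Z$ of $Z_\alpha\times_XY$, for some $\alpha$. Choose a point $(z,y)\in\tilde Z$, and let $Z$ be the component of $Z_\alpha$ through $z$. By Lemma \ref{L:split}, the point $z$ is marked and rational over $\F$. The smooth curves $Z_\alpha$ and $Z_\alpha\times_XY$ are defined over $\F$, and hence so are their components $Z$ and $\tilde Z$ through the rational points $z$ and $(z,y)$.

By Proposition \ref{P:curves}(ii), $Z\simeq\mathbb P^1_\F$. As $\mathbb P^1$ is simply connected, the \'etale map $\tilde Z\to Z$ is an isomorphism. By Lemma \ref{L:const}, the $p^2+1$ rational points of $Z$ all lie above split points, so they are marked by Lemma \ref{L:split}. But $Z$ has only $p^2+1$ marked points. So every marked point of $Z$ is rational and lies above a split point. This proves the claim.

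The scheme $\Sigma_1\setminus\Sigma_0$ is smooth, so distinct irreducible components of $Y_1$ meet only above $\Sigma_0$. By hypothesis $Y_1$ contains a good point, and by Lemma \ref{L:conn} it is connected. Applying the claim along chains of components, we see that every point above $\Sigma_0$ is good. In particular this holds for every point above a split point. \hfill$\Box$

\section{Proof of the main results}\label{S:main}

We return to characteristic zero and keep $Y$, $E$, $x_0$ and $y_0$ from \S\ref{S:key}. The next lemma produces split points.

\begin{lemma}\label{L:CM}
Let $x\in X$ be special, and let $L=E\cdot E(x)$. Consider the primes $\lambda$ of $L$ for which $L_\lambda$ is the unramified quadratic extension of $\Q_p$ and its Frobenius $\sigma$ induces $\iota$ on $L$. For almost all such $\lambda$, the point $x$ is rational over $L_\lambda$ and its reduction is split.
\end{lemma}

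\begin{proof}
Write $x=[h,1]$. We have $\sigma\mu_x=\iota\mu_x=-\mu_x$. So for $s\in L_\lambda^\times$,
$$r_L(s)=\mu_x(s)\cdot\sigma(\mu_x(s))=\mu_x\bigl(s/\sigma(s)\bigr).$$
This element lies in $U_p$ if $p$ is large. By \eqref{E:rec}, the point $x$ is rational over $L_\lambda$, and the $p$-adic Galois representation at $x$ is given by $\art(s)\mapsto\mu_x(s/\sigma(s))$.

After extending coefficients, the adjoint representation is therefore a sum of powers of $\chi/\sigma\chi$, where $\chi$ is the Lubin--Tate character of $L_\lambda$ for the uniformizer $p$. On the isocrystals of $\chi$ and of $\sigma\chi$, the operator $\varphi^2$ is the same scalar $p^{\pm1}$. So it is the identity on the isocrystal of any power of $\chi/\sigma\chi$. Now apply Theorem \ref{T:models}(c).
\end{proof}

\noindent{\it Proof of Theorem \ref{T:rec}.} Let $x$ be a special point, and put $L=E\cdot E(x)$ and $\mathcal H=\Gal(\Qb/L)$. The field $L$ is stable under $\iota$, so $\iota$ normalizes $\mathcal H$. Let $y\in Y(\Qb)$ lie above $x$. We claim that
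\begin{equation}\label{E:inv}
\tau^2y=y\qquad\text{for every }\tau\in\iota\mathcal H .
\end{equation}

Choose a finite Galois extension $L'/\Q$ that contains $L$ and over which $y$ is rational. By Chebotarev's theorem there are infinitely many primes $\mathfrak P$ of $L'$ whose Frobenius element is $\tau|_{L'}$. Each of them lies above an inert prime of $E$. For almost all of them, Lemma \ref{L:CM} shows that both $x_0$ and $x$ reduce to split points. The reduction of $y_0$ is rational over $\F_{p^2}$. By Theorem \ref{T:key}, so is the reduction of $y$. Thus $\tau^2y$ and $y$ have the same reduction modulo infinitely many primes, which proves \eqref{E:inv}.

Let $\mathcal H_0$ be the closed subgroup generated by the elements $\tau^2$ with $\tau\in\iota\mathcal H$. It is normal in $\langle\iota\rangle\mathcal H$ and contained in $\mathcal H$. For $\eta\in\mathcal H$, the relation $(\iota\eta)^2\in\mathcal H_0$ says that $\iota\eta\iota^{-1}=\eta^{-1}$ in $\mathcal H/\mathcal H_0$. So inversion is an automorphism of $\mathcal H/\mathcal H_0$, and this group is abelian. By \eqref{E:inv}, $\mathcal H_0$ fixes $y$. Hence $y$ is rational over $L^{\rm ab}$. \hfill$\Box$

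\vskip2mm
\noindent{\it Proof of Theorem \ref{T:main}.} Let $N\subset\Gamma$ be any normal subgroup of finite index. By Theorem \ref{T:rec}, whose field $E$ was chosen Galois over $\Q$, the covering $N\backslash\cD^+$ is abelian at special points. By Theorem \ref{T:hecke}, the group $C\cap\widehat N$ is normalized by $\pi^{-1}(G(K_w))$ for every isotropic $w$. These groups form a base of neighborhoods of $1$ in $C$, so Proposition \ref{P:red} applies. \hfill$\Box$

\vskip2mm
\noindent{\it Proof of Corollary \ref{C:lattices}.} By Margulis's arithmeticity theorem \cite{Mar}, the lattice comes from an absolutely almost simple simply connected group $G$ over a number field $K$. The noncompact archimedean localizations of $G$ are locally isomorphic to the given simple factors. A complex place would contribute a noncompact factor that is not Hermitian. So $K$ is totally real and (Herm) holds. \hfill$\Box$

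\vskip2mm
\noindent{\it Proof of Corollary \ref{C:PIG}.} Removing the anisotropic finite places from $S$ does not change the commensurability class of $\Lambda$, so Theorem \ref{T:main} applies. Since the congruence kernel is finite, $\widehat\Lambda$ is a product of finitely many procyclic subgroups \cite[Theorem 2]{PlR}, say of $k$ of them. By the normal subgroup theorem \cite{Mar}, the group $\Lambda/\Lambda^{(n)}$ is finite. It is therefore a product of $k$ cyclic groups whose orders divide $n$. \hfill$\Box$

\section{Final remarks}\label{S:final}

The condition \eqref{E:orth} cannot be dropped. For $\mathrm{SU}(n,1)$ with $n\ge2$, the one-dimensional stratum is made of Fermat curves of degree $p+1$ \cite{VW}, and these have many \'etale coverings. Moreover, some cocompact lattices in $\mathrm{SU}(n,1)$ have infinite congruence kernel \cite{Kaz}.

On the other hand, \S\S\ref{S:red}--\ref{S:special} use no hypothesis on the rank. They show that for any compact Shimura variety attached to $G$, the congruence kernel is finite provided that all finite coverings are abelian at special points. In particular, the ball quotients of \cite{Kaz} have finite coverings for which the conclusion of Theorem \ref{T:rec} fails.

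We have not proved Serre's conjecture in full. Our argument does not treat Hermitian groups with a factor of rank one. It also needs the locally symmetric space to be an algebraic variety, so it says nothing about groups with a noncompact non-Hermitian factor, or about groups that are compact at all archimedean places. Outside type $\mathsf A$, the following case seems to us the most natural one to consider next.

\vskip2mm
\noindent{\bf Problem I.} {\it Prove the congruence subgroup property for the anisotropic trialitarian lattices in $\mathrm{Spin}(4,4)$, $\mathrm{Spin}(5,3)$ and $\mathrm{Spin}_8(\mathbb C)$.}
\vskip2mm

By \cite{CRRZ}, the anisotropic groups of Corollary \ref{C:PIG} are not boundedly generated. The corollary bounds the index of $\Lambda^{(n)}$, but our proof gives no control on the number of $n$-th powers needed to write an element of $\Lambda^{(n)}$.

\vskip2mm
\noindent{\bf Problem II.} {\it Let $\Lambda$ be as in Corollary \ref{C:PIG}, and fix $n$. Is every element of $\Lambda^{(n)}$ a product of a bounded number of $n$-th powers?}

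\end{document}
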